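\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bc}{{\mathbb C}}
\newcommand{\bq}{{\mathbb Q}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\qb}{\overline{\mathbb Q}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}}
\newcommand{\eop}{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}{Example}[section]

\begin{document}

\title{The Strong Tits Alternative and J{\o}rgensen's Inequality\\
in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove versions of the strong Tits alternative whose bounds are polynomial
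or quasi-polynomial in the dimension. Suppose that a finite subset of
${\rm GL}(d,\bc)$ generates a group which is not virtually solvable. If all
elements of this group are diagonalisable, for instance if it lies in
${\rm U}(d)$, then two words of length at most $\exp(C\log^4d)$ generate a free
group of rank two. If instead some generator has, modulo the solvable radical,
an eigenvalue which is not a root of unity, then length $d^C$ suffices. In both
cases a length linear in $d$ can be necessary.

As applications, we obtain a J{\o}rgensen type inequality in rank one with no
condition on rotational parts, a quasi-polynomial Margulis lemma for all
compact locally symmetric orbifolds of non-compact type, and estimates for
collars and volumes.
\end{abstract}

\section{Introduction}

Two M\"obius transformations which generate a discrete, non-elementary group
cannot both be close to the identity, and J{\o}rgensen's inequality \cite{jor}
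says how close they can be. It was extended to real hyperbolic $n$-space by
Martin \cite{mar} and by Friedland and Hersonsky \cite{fh}. Cao and Parker
\cite{cp} proved a version for complex and quaternionic hyperbolic $n$-space
and used it to construct collars. These inequalities concern isometries with a
small rotational part. To reach a general isometry one takes a power supplied
by the pigeonhole principle, and this costs a factor exponential in $n$. For
groups with torsion the loss is greater. The general lower bound for the
Margulis constant recorded in Belolipetsky's survey \cite{bel}, which comes
from \cite{bgs}, is of the form $e^{-Cn^2}$, whereas the upper bound given
there, due to Kapovich, is $C/\sqrt n$. Belolipetsky suggests that there should
be a polynomial lower bound.

A different way to bound displacements from below is to find short words which
generate a free group. By Tits \cite{tits}, a finitely generated linear group
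is virtually solvable or contains a {\sl free pair}, that is, a basis of a free
subgroup of rank two. Following work of Eskin, Mozes and Oh \cite{emo} and of
Breuillard and Gelander \cite{bg2}, Breuillard \cite{bre1} proved the {\sl
strong Tits alternative}: in ${\rm GL}(d)$ the word length of such a pair can
be bounded in terms of $d$ alone. In this paper we study how this length
depends on $d$.

By a {\sl generating set} we always mean a finite set $S$ with
$1\in S=S^{-1}$. For $\Gamma<{\rm GL}(d,\bc)$, let $\fs(\Gamma)$ be the Lie
algebra of the Zariski closure of $\Gamma$ modulo its solvable radical. The
group $\Gamma$ acts on $\fs(\Gamma)$ by conjugation. The letter $C$ denotes a
positive absolute constant, not always the same one. Our main result is:

\begin{thm}\label{main}
Let $S$ be a generating set of a subgroup $\Gamma$ of ${\rm GL}(d,\bc)$ which
is not virtually solvable. Then $S^N$ contains a free pair, where
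\begin{itemize}
\item[(i)] $N\le d^C$, if some element of $S$ acts on $\fs(\Gamma)$ with an
eigenvalue which is not a root of unity;
\item[(ii)] $N\le\exp(C\log^4d)$, if every element of $\Gamma$ is
diagonalisable;
\item[(iii)] $N\le\exp(d^C)$ in all cases.
\end{itemize}
\end{thm}

Part (ii) covers all subgroups of ${\rm U}(d)$ and all subgroups of cocompact
lattices in semisimple groups, with or without torsion. Example \ref{ex} shows
that $N\ge d/64$ can be necessary in (i) and (ii). The theorem bounds the
exponential growth rate of $\Gamma$ from below by $3^{1/N}$. In the other
direction, Sauer and Schesler \cite{ss} give linear groups whose growth rates
tend to $1$ polynomially fast in $d$. We have not been able to remove the
hypothesis from (ii). In particular, for an arbitrary subgroup of
${\rm GL}(d,\bz)$ we only obtain (iii).

The main step is a bound for escaping from subvarieties.

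\begin{thm}\label{escape}
Let $G<{\rm GL}(\fg)$ be the adjoint group of a complex simple Lie algebra
$\fg$ of dimension $d$, and let $S$ be a generating set of a Zariski dense
subgroup of $G$. If a polynomial of degree $k\ge1$ in the matrix entries does
not vanish identically on $G$, then it is non-zero at some word of length at
most $N\log(k+1)$. Here $N$ satisfies the bounds of Theorem \ref{main}.
\end{thm}

The logarithmic dependence on $k$ is due to Becker and Breuillard \cite{bb},
who deduce it from a uniform spectral gap. Their estimate loses a factor
$4^{d^2}$, in addition to the constant in Breuillard's height gap theorem
\cite{bre2}. The ping-pong estimates of \cite{bre1} also have exponential
losses. The proof of the height gap by Chen, Hurtado and Lee \cite{chl} uses
words for whose length they give a doubly exponential bound, and they record
Breuillard's question whether the gap is polynomial in $d$.

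We follow Breuillard's plan of bounding a height from below and then playing
ping-pong at a well chosen place of a number field. The point is that we carry
out the second step with only polynomial loss, for every Zariski dense subgroup
of a simple group. Two devices make this possible. A bounded monotone function
on the Grassmannian gives expansion without any transversality assumption. An
interpolation determinant then turns escape from subvarieties into quantitative
transversality, even in representations of exponentially large dimension.

\medskip

We now return to geometry. Let $X$ be a symmetric space of non-compact type and
of real dimension $n$, with sectional curvature in $[-1,0]$ and distance
$\rho$.

\begin{thm}\label{jorg}
Suppose that $X$ has rank one. Let $g_1,\ldots,g_r$ be isometries of $X$, with
$g_1$ loxodromic. If there is a point $x$ with $\rho(x,g_ix)\le n^{-C}$ for
all $i$, then $\langle g_1,\ldots,g_r\rangle$ is elementary or non-discrete.
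\end{thm}

\begin{thm}\label{marg}
Let $X$ have any rank, and let $\Gamma$ be a discrete group of semisimple
isometries of $X$, for example a cocompact one. For every $x\in X$, the
elements $\gamma\in\Gamma$ with $\rho(x,\gamma x)\le\exp(-C\log^4n)$ generate a
virtually abelian group.
\end{thm}

Kapovich's examples have no parabolic elements, so the constant in Theorem
\ref{marg} cannot exceed $C/\sqrt n$. The theorem does not apply to orbifolds
with cusps.

\begin{cor}\label{geom}
Suppose that $X$ has rank one and that $\Gamma$ is a discrete group of
isometries of $X$.
\begin{itemize}
\item[(i)] If $g\in\Gamma$ is loxodromic with translation length $l<n^{-C}$,
then the tube of radius $(n^{-C}-l)/2$ about its axis is precisely invariant
under the stabiliser of the axis. Such tubes about distinct axes are disjoint.
\item[(ii)] If the orbifold $X/\Gamma$ is compact, then it contains an embedded
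ball of radius $\exp(-C\log^4n)$, and its volume is at least
$\exp(-Cn\log^4n)$.
\end{itemize}
\end{cor}

The collars in (i) are narrow, but they exist as soon as $l$ is polynomially
small. The collars of \cite{cp} which depend only on length require $l$ to be
exponentially small. For compact real hyperbolic orbifolds of large dimension,
(ii) improves the volume bound of Adeboye and Wei \cite{aw}, which decays
faster than $e^{-n^2/C}$.

The paper is arranged as follows. Section 2 fixes notation and collects
elementary estimates. In Section 3 we bound the height of a generating set from
below. Section 4 treats escape from subvarieties. Theorems \ref{main} and
\ref{escape} are proved in Section 5, and the geometric results in Section 6.

\section{Background}

We use standard facts about Chevalley groups and their buildings, for which see
\cite{ste,bt}. Let $\fg$ be a split simple Lie algebra of dimension $m\ge3$,
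with a Chevalley basis and Killing form $\langle\cdot,\cdot\rangle$. Let
$G<{\rm SL}(\fg)$ be its adjoint group. Write $T$ for the diagonal torus,
$U^\pm$ for the maximal unipotent subgroups, $X_\alpha$ for the root vectors,
$\alpha_i$ for the simple roots and $\theta$ for the highest root. Every
element of $G$ has $1$ as an eigenvalue.

Let $\Omega$ be $\bc$ or an algebraic closure of $\bq_p$. In the first case put
$\chi=1$, let $K$ be the standard compact form of $G$, and give $\fg$ the
$K$-invariant Hermitian norm coming from the Killing form. Then
$\|X_\theta\|=\|X_{-\theta}\|$, and the basis vectors have squared norm at most
$9m$. In the second case put $\chi=0$, let $K$ be the group of integral points
of $G(\Omega)$, and use the maximum norm in the Chevalley basis. In both cases
the weight spaces of $T$ are orthogonal, and
$$
G(\Omega)=KT^+K=KU^+T=TU^-K,\qquad
T^+=\{a\in T:\ |\alpha_i(a)|\ge1\hbox{ for all }i\}.
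$$
Put $\ell(g)=\log\|g\|$. If $g\in KaK$ with $a\in T^+$, then
$\ell(g)=\ell(g^{-1})=\log|\theta(a)|$.

Let $R_k$ be the space of functions on $G$ given by polynomials of degree at
most $k$ in the matrix entries. It is invariant under translations. It is also
invariant under inversion, since $G$ preserves the Killing form. Note that
$\dim R_2\le m^4$. For $f\in R_k$ with coefficients in $\Omega$, put
$\|f\|=\sup_K|f|$.

\begin{lem}\label{norms}
This supremum is attained. For $f\in R_k$, $f'\in R_{k'}$ and $g\in G(\Omega)$,
$$
|f(g)|\le m^{k\chi}e^{k\ell(g)}\|f\|,\qquad
\|ff'\|\ge e^{-9m(k+k')\chi}\|f\|\,\|f'\|.
$$
\end{lem}

\pf{Proof.}
For $\kappa,\kappa'\in K$, the function $t\mapsto f(\kappa t\kappa')$ on $T$ is
a combination of at most $m^k$ characters, each a sum of at most $k$ roots. Its
coefficients are bounded by its supremum on $T\cap K$. This gives the first
inequality.

If $\chi=0$, a non-zero $f$ is a scalar multiple of an integral function with
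non-zero reduction. The special fibre of $G$ is smooth and irreducible, so the
norm is attained and is multiplicative. If $\chi=1$, choose points of $K$ where
$|f|$ and $|f'|$ are largest. They lie in a common set
$\kappa(T\cap K)\kappa'$. Up to monomial factors, $f$ and $f'$ restrict there
to polynomials in the simple roots, of degrees at most $12k$ and $12k'$ in each
variable. The Mahler measure is multiplicative, and the supremum of the first
polynomial lies between its Mahler measure and $2^{12km}$ times that measure.
The same holds for the second with $k'$, and the inequality follows.
\eop

If $\varphi$ is a function on the eigenvalues of $y$, let $\varphi(y)$ be the
operator which is multiplication by $\varphi(\lambda)$ on the generalised
eigenspace of each $\lambda$.

\begin{lem}\label{calc}
Let $y\in G(\Omega)$, $\ell=\ell(y)$ and $0<\delta\le1$. Suppose that
$|\varphi|\le1$, and that $|\lambda-\mu|\ge\delta e^{-\ell}$ whenever
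$\varphi(\lambda)\ne\varphi(\mu)$.
\begin{itemize}
\item[(i)] If $\chi=1$ and $0<x\le1$, then
$\log\|\varphi(y)\|\le5m^2\ell/x+m\log^+(x/\delta)$.
\item[(ii)] If $\chi=0$ and $\varphi$ takes values in $\{0,1\}$, then
$\log\|\varphi(y)\|\le2m^2\ell+m^2\log(1/\delta)$.
\end{itemize}
\end{lem}

\pf{Proof.}
(i) In a suitable orthonormal basis $y=D+Y$, with $D$ diagonal and $Y$ strictly
upper triangular. Let $s_i$ be the singular values of $y$. Since $\det y=1$, we
have $\sum|\lambda_i|^2\ge m$ and
$$
\|Y\|^2\le\sum s_i^2-m=\sum(s_i^2-1-2\log s_i)\le2m(e^\ell-1)^2.
$$
Hence $\|Y\|\le m\ell e^\ell$. Extend $\varphi$ to be constant on each disc of
radius $r=\delta e^{-\ell}/3$ about an eigenvalue. The boundary of the union of
these discs has length at most $2\pi rm$. Apply Cauchy's formula on it and
expand the resolvent in powers of $Y$. This gives
$$
\|\varphi(y)\|\le1+m\sum_{j=1}^{m-1}(\|Y\|/r)^j
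\le(1+3m\ell e^{2\ell}/\delta)^m.
$$
Now use $\log(1+3m\ell/\delta)\le3m\ell/x+\log^+(x/\delta)$.

(ii) Factor the characteristic polynomial as $F_0F_1$ according to the value of
$\varphi$. The resultant is $A_0F_0+A_1F_1$, where both terms are integer
polynomials in the variable and the roots, homogeneous of degree
$j=\deg F_0\deg F_1\le m^2$. The operator $\varphi(y)$ is $(A_0F_0)(y)$ divided
by the resultant. So its norm is at most $e^{j\ell}(\delta e^{-\ell})^{-j}$.
\eop

From now until the end of the proof of Proposition \ref{pingpong},
$S\subset G(\qb)$ is a generating set of a Zariski dense subgroup $\Gamma$ of
$G$. Let $\Bbbk$ be a number field containing the entries of $S$. Each place
$v$ of $\Bbbk$ is given by an embedding in a field $\Omega_v$ as above. For a
finitely supported function $c$ on the places, write
$$
\int c=\frac1{[\Bbbk:\bq]}\sum_v[\Bbbk_v:\bq_v]\,c_v .
$$
Thus $\int\chi=1$, and the product formula reads $\int\log|\alpha|=0$ for
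$\alpha\in\Bbbk^\times$.

Choose $\beta_v\in G(\Omega_v)$, equal to $1$ for almost all $v$. At the place
$v$ we always replace a matrix $Z$ by $\beta_vZ\beta_v^{-1}$, and a subspace
$W$ by $\beta_vW$. Let $e_v=\max_{s\in S}\ell_v(s)$, and let $e_v^*$ be the
infimum of $e_v$ over all $\beta_v$. Put
$$
E=\int e,\qquad E^*=\int e^*,\qquad H(y)=\int\ell(y).
$$
The number $E^*$ is a form of Breuillard's minimal height \cite{bre2}. We
enlarge $\Bbbk$ when convenient, each new place inheriting $\Omega_v$ and
$\beta_v$ from the place below it. This does not change these quantities.

The next lemma is a standard use of the Vandermonde determinant; compare
\cite{mw}.

\begin{lem}\label{vand}
Let $n\ge2$ and $\alpha\in\Bbbk^\times$, with $\alpha^j\ne1$ for $0<j<n$. Then
$$
\int\log^+\frac{(3n)^{-\chi}}{|\alpha-1|}\le\frac{\log n}{n-1}
+n\int\log^+|\alpha|.
$$
For every root of unity $\alpha\ne1$, the archimedean places contribute at most
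$(\log n)/(n-1)$ to the left hand side.
\end{lem}

\pf{Proof.}
Let $\Delta=\prod_{0\le i<j<n}(\alpha^j-\alpha^i)\ne0$. Hadamard's inequality
gives
$$
\log|\Delta|\le\tfrac12\chi\, n\log n+\tfrac12n(n-1)^2\log^+|\alpha|.
$$
At places where $|\alpha-1|<(3n)^{-\chi}$, each factor of $\Delta$ has absolute
value at most $(3n)^\chi|\alpha-1|$. The product formula now gives the first
statement. For the second, note that the archimedean contribution is zero if
$\alpha$ has order less than $n$.
\eop

\begin{lem}\label{span}
A non-zero function on $\Gamma$ which lies in a left invariant space of
dimension at most $D$ is non-zero somewhere on $S^D$. In particular, $S^{m^2}$
spans $\End(\fg)$.
\end{lem}

\pf{Proof.}
The subspaces of functions vanishing on $S^j$ decrease with $j$. Once two
consecutive ones agree they are invariant, and so zero. The second statement
follows since $\Gamma$ spans $\End(\fg)$, by Burnside's theorem.
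\eop

\section{Lower bounds for the height}

\begin{prop}\label{height}
We have $E^*\ge1/A$, where
\begin{itemize}
\item[(i)] $A=m^C$, if some element of $S$ has an eigenvalue which is not a
root of unity;
\item[(ii)] $A=\exp(C\log^4m)$, if every element of $\Gamma$ is diagonalisable;
\item[(iii)] $A=\exp(m^C)$ in all cases.
\end{itemize}
\end{prop}

We need two lemmas. The first rests on the fact that the commutator of two
orthogonal projections has norm at most $1/2$.

\begin{lem}\label{torsion}
There is an absolute constant $C_0$ with the following property. If
$y\in\Gamma$ and $E,H(y)\le m^{-C_0}$, then every eigenvalue of $y$ is a root
of unity whose order has no prime factor $p\ge m^{C_0}$.
\end{lem}

\pf{Proof.}
Put $n=m^{12}$ and take $C_0\ge12$. If the conclusion fails, there is a prime
$p\ge n$ such that some eigenvalue is not a root of unity of order prime to
$p$. Let $P$ be the spectral projection onto all such eigenvalues. Then
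$P\ne0,1$. If $\alpha$ is the ratio of such an eigenvalue to one of the others,
then $\alpha^j\ne1$ for $0<j<n$, and $\int\log^+|\alpha|\le2H(y)$. Let
$\delta_v$ be the minimum of $1$ and of the at most $m^2$ numbers
$|\alpha-1|_v$.

Put $t_v=\log\|2P-1\|_v$ at archimedean places and $t_v=\log\|P\|_v$ elsewhere.
Lemma \ref{calc} with $x=1/(3n)$, and Lemma \ref{vand}, give
$$
\int t\le15m^2nH(y)+m^4\Bigl(\frac{\log n}{n-1}+2nH(y)\Bigr)\le\frac1{10}
$$
when $C_0$ is large.

A commuting family of projections is finite. Since $G$ is connected and
irreducible on $\fg$, it follows that $P$ does not commute with all its
conjugates. By Lemma \ref{span}, there is $\gamma\in S^{m^4}$ such that
$Z=PP'-P'P\ne0$, where $P'=\gamma P\gamma^{-1}$. There is then
$\gamma'\in S^{m^2}$ with $\tr(Z\gamma')\ne0$, so $Z\gamma'$ has an eigenvalue
$\mu\ne0$. As $4Z$ is the additive commutator of $2P-1$ and $2P'-1$, at every
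place we have
$$
\log|\mu|_v\le-\chi_v\log2+2t_v+3m^4e_v .
$$
The integral of the right hand side is negative, which contradicts the product
formula.
\eop

\begin{lem}\label{frob}
Let $1\ne g\in\Gamma$, let $\mathcal P$ be a finite set of primes, and put
$D=\prod_{p\in\mathcal P}m^{5p}$. There is $\gamma\in S^D$ such that, for every
$p\in\mathcal P$, the commutator $[g,\gamma]=g\gamma g^{-1}\gamma^{-1}$ has an
eigenvalue which is not a root of unity of order prime to $p$.
\end{lem}

\pf{Proof.}
Choose $\sigma_p\in{\rm Gal}(\qb/\bq)$ which raises every root of unity of
order prime to $p$ to the power $p$. Put
$$
\tau_j(\gamma)=\tr\bigl([g,\gamma]^j\bigr),\qquad
f_p(\gamma)=\tau_p(\gamma)-\sigma_p\bigl(\tau_1(\gamma)\bigr).
$$
It suffices to find $\gamma\in S^D$ where $\prod f_p$ is non-zero. Since
$\tau_p\in R_{2p}$, the function $f_p$ lies in an invariant space of dimension
at most $m^{4p}+m^4\le m^{5p}$. By Lemma \ref{span}, we need only show that
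$\prod f_p$ does not vanish on all of $\Gamma$.

Embed $\Gamma$ in a power of $G$ by
$\gamma\mapsto(\gamma,(\sigma_p\gamma)_{p\in\mathcal P})$, and let $\mathbf H$
be its Zariski closure. Each $f_p$ is a regular function on the corresponding
projection $\mathbf H_p<G\times G$. By Goursat's lemma, $\mathbf H_p$ is
$G\times G$ or the graph of an automorphism of $G$. In particular it is
connected, so the irreducible variety $\mathbf H^0$ maps onto it. Hence it is
enough to show that no single $f_p$ vanishes on $\mathbf H_p$.

Suppose that $f_p$ does vanish. If $\mathbf H_p=G\times G$, then $\tau_p$ is
constant. If $\mathbf H_p$ is a graph, then $\sigma_p$ fixes all traces of
elements of $\Gamma$, because automorphisms of $G$ preserve the adjoint trace.
So $\tau_p=\tau_1$ on $G$. However, for $X\in\fg$ and $Y=(g-1)X$,
$$
\tau_j\bigl(\exp(t\ad X)\bigr)=m+\tfrac12j^2t^2\langle Y,Y\rangle+O(t^3).
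$$
In both cases, then, $\langle Y,Y\rangle=0$ for all $X$. This means that
$(g^{-1}-1)(g-1)=0$. Thus $g=\exp(\ad X_0)$ with $(\ad X_0)^2=0$. The
Jacobson--Morozov theorem gives $X_0=0$, a contradiction.
\eop

\pf{Proof of Proposition \ref{height}.}
It suffices to bound $E$ from below for an arbitrary choice of the $\beta_v$.
Part (i) is immediate from Lemma \ref{torsion}. For (iii), apply Lemma
\ref{frob} to some $g\in S$ and a single prime between $m^{C_0}$ and
$2m^{C_0}$. By Lemma \ref{torsion} we must have $(2D+2)E>m^{-C_0}$.

For (ii), suppose that $E\le\exp(-C_1\log^4m)$ with $C_1$ large. By Lemma
\ref{torsion}, all eigenvalues of elements of $S^{m^2}$ are roots of unity. Over
a non-archimedean local field, the joint spectral radius of $S$ is the largest
of the numbers $|\lambda|^{1/q}$, where $q\le m^2$ and $\lambda$ is an
eigenvalue of an element of $S^q$; see Lemma 2.1(a) of \cite{bre2}. Therefore
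all traces in $\Gamma$ are algebraic integers. Since $\Gamma$ spans
$\End(\fg)$, it is bounded at each finite place, and so it preserves a lattice
there.

For the rest of this proof we use the norms of these lattices at the finite
places. The proofs of Lemmas \ref{calc}(ii) and \ref{torsion} are unaffected,
and now only archimedean places contribute to $E$ and $H$. For each prime $p$,
fix an embedding of $\qb$ in $\overline{\bq}_p$ and an invariant lattice there.
Let $r_p(g)$ be the rank of $g-1$ on the reduction of this lattice.

Let $\mathcal P$ consist of the first $\lceil4\log m\rceil+5$ primes. The
number $D$ of Lemma \ref{frob} is then at most $\exp(C\log^4m)$. Call $y$ {\sl
small} if $H(y)\le m^{-C_0}$. The next claim adapts the device, used by Babai
and Seress \cite{bs} for permutations, of shrinking the support of an element
by taking a power.

\pf{Claim 1:} Let $y=[g,\gamma]$ be given by Lemma \ref{frob}, and suppose that
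$y$ is small. Then for every prime $p$ we have $r_p(g)\ge1$, and there are a
prime $q$ and a power $g'\ne1$ of $y$ with $r_q(g')\le r_p(g)/2$.

\smallskip
As $y$ is diagonalisable, Lemma \ref{torsion} shows that it has finite order.
This order is divisible by every prime in $\mathcal P$. For an element $z$ of
finite order, write $z_q$ and $z_{q'}$ for its $q$-part and its prime-to-$q$
part. Put $z=y_{p'}$ and $r=r_p(g)$. We have $r_p(y)\le2r$, and reduction is
injective on roots of unity of order prime to $p$. So at most $2r$ eigenvalues
of $z$, counted with multiplicity, differ from $1$. Since $z\ne1$, this gives
$r\ge1$.

Choose one of the $m$ eigenvalues of $z$ uniformly at random, and call it
$\lambda$. Each value has probability at least $1/m$, so the entropy of
$\lambda$ is at most $(2r/m)(\log m+1)$. The chain rule gives Han's inequality
$$
\sum_q\Ent(\lambda_q\mid\lambda_{q'})\le\Ent(\lambda).
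$$
Hence some $q\in\mathcal P\setminus\{p\}$ has
$\Ent(\lambda_q\mid\lambda_{q'})\le r/(2m)$. Put $g'=z_q\ne1$.

The lattice at $q$ is the direct sum of its intersections with the eigenspaces
of $z_{q'}$, because the order of $z_{q'}$ is prime to $q$. Take one such
eigenspace, of dimension $a$. Let $\zeta$ be the most frequent eigenvalue of
$g'$ on it, of multiplicity $a'$. Then $g'-\zeta$ has rank $a-a'$ there, and
$\zeta$ reduces to $1$. On the other hand, the entropy of $\lambda_q$
conditioned on this eigenspace is at least $\log(a/a')\ge1-a'/a$. Summing over
the eigenspaces,
$$
r_q(g')\le\sum(a-a')\le m\Ent(\lambda_q\mid\lambda_{q'})\le r/2 .
$$
Claim 1 follows.

\medskip
The element $g'$ may be a very long word. Nevertheless its height stays small.
Put $J=\lfloor\log_2m\rfloor+1$.

\pf{Claim 2:} Let $j\le J$ and $g_0\in S$. For $i\le j$, let
$y_i=[g_i,\gamma_i]$ with $\gamma_i\in S^D$. Suppose that, for $i<j$, the
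element $y_i$ has finite order and $g_{i+1}$ is a power of $y_i$. Then $y_j$ is
small.

\smallskip
At an archimedean place $v$, let $\delta_v$ be the minimum of $1$ and of the
numbers $|\alpha-1|_v$, where $\alpha\ne1$ is a ratio of two eigenvalues of some
$y_i$ with $i<j$. We have $\ell_v(y_i)\le2\ell_v(g_i)+2De_v$. Lemma
\ref{calc}(i), with $x=\delta_v$ and with $x=1$, gives
$$
\ell_v(g_{i+1})\le\min\bigl\{5m^2\ell_v(y_i)/\delta_v,\
5m^2\ell_v(y_i)+m\log(1/\delta_v)\bigr\}.
$$
By induction,
$$
\ell_v(y_j)\le(12m^2)^J\min\bigl\{4De_v\delta_v^{-J},\
4De_v+\log(1/\delta_v)\bigr\}.
$$
Let $n\ge2$. We use the first bound where $\delta_v\ge(3n)^{-2}$. At the other
places we use the second, together with
$\log(1/\delta_v)\le2\log^+\bigl(1/(3n\delta_v)\bigr)$. Lemma \ref{vand} then
yields
$$
H(y_j)\le(12m^2)^J\Bigl(4D(3n)^{2J}E+2Jm^2\frac{\log n}{n-1}\Bigr).
$$
Take $n=\lceil\exp(C_2\log^2m)\rceil$. If first $C_2$ and then $C_1$ is large
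enough, the right hand side is at most $m^{-C_0}$. Claim 2 follows.

\medskip
Start with any $1\ne g_0\in S$ and apply the two claims alternately. We obtain
$g_J\ne1$ and a prime $p$ with $1\le r_p(g_J)\le m/2^J<1$. This contradiction
proves (ii).
\eop

\section{Escape from subvarieties}

In this section and in Proposition \ref{pingpong} we assume only that
$E^*\ge1/A$ for some $A\ge1$. We choose the $\beta_v$ so that $E\le2E^*$. A
number is {\sl polynomial} if it is at most $(mA)^C$. A finitely supported
function $c\ge0$ on the places is {\sl moderate} if $(\int c)/E^*$ is
polynomial. The functions $e$, $\chi$ and $\log^+(1/|2|)$ are moderate.

The first lemma finds a place where some short word dominates a given moderate
function. It uses the square root growth of displacement in non-positive
curvature; compare \cite{bre2,bf}.

\begin{lem}\label{place}
Let $c$ be moderate and let $Q\ge1$ be polynomial. There are a place $v$, a
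real number $b>c_v$ and an element $x\in\Gamma$ of polynomial word length such
that $\ell_v(x)=Qb$.
\end{lem}

\pf{Proof.}
Give $G(\Omega_v)/K$, with base point $o$, the invariant metric for which
$\rho(o,ao)^2=\sum_\alpha\log^2|\alpha(a)|$ when $a\in T$. Then
$\ell(g)\le\rho(o,go)\le\sqrt m\,\ell(g)$. This space is a symmetric space, or
a subset closed under midpoints of the union of the Bruhat--Tits buildings over
finite extensions of $\Bbbk_v$. So the CAT(0) midpoint inequality holds in it.

Let $r_j$ be the infimum of the radii of balls containing $S^jo$. Suppose that
$S^{j+1}o$ lies in the ball of radius $r$ about $z$. Choose $s\in S$ with
$\rho(z,sz)\ge e_v^*$. The set $S^jo$ lies within $r$ of both $z$ and
$s^{-1}z$. Using their midpoint gives $r_j^2\le r^2-(e_v^*)^2/4$. Hence
$r_j\ge\sqrt j\,e_v^*/2$, and so
$$
\max_{x\in S^j}\ell_v(x)\ge\tfrac12\sqrt{j/m}\;e_v^* .
$$
For a suitable polynomial $j$, the integral of the right hand side exceeds
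$Q\int c$. Thus $\ell_v(x)>Qc_v$ for some $v$ and some $x\in S^j$. Put
$b=\ell_v(x)/Q$.
\eop

The next lemma, proved by the method of interpolation determinants, compares
the norm of a polynomial with its values on short words. The loss depends on a
ratio of two dimensions, and not on the dimensions themselves.

\begin{lem}\label{remez}
Let $k\le M$, and put $D=\dim R_M$ and $D'=\dim R_{M-k}$. Suppose that no
non-zero element of $R_M$ vanishes on $S^L$, and that $M$, $L$ and $D/D'$ are
polynomial. Then there are a set $F\subset S^L$ of $D$ elements and a moderate
$c$ such that
$$
\max_{\gamma\in F}|f(\gamma)|_v\ge e^{-c_v}\|f\|
$$
for every place $v$ and every $f\in R_k$ with coefficients in $\Omega_v$.
\end{lem}

\pf{Proof.}
Choose a basis $f_1,\ldots,f_D$ of $R_M$ consisting of monomials of degree at
most $M$ in the functions $g\mapsto\langle X,gY\rangle$, where $X$ and $Y$ are
in the Chevalley basis. Then $\|f_i\|\le(9m)^{M\chi}$ at every place. Choose
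$F=\{\gamma_1,\ldots,\gamma_D\}\subset S^L$ with
$\Delta=\det(f_i(\gamma_j))\ne0$. Conjugation by $\beta_v$ does not change
$\Delta$, since $G$ has no non-trivial characters.

Fix $v$ and $f$ with $\|f\|=1$, and put $\epsilon=\max_F|f|$. We choose
$u_i\in R_M$ and $\kappa_i\in K$ successively, for $1\le i\le D$, so that $u_i$
vanishes at $\kappa_1,\ldots,\kappa_{i-1}$ and $u_i(\kappa_i)=1=\|u_i\|$. The
space $fR_{M-k}$ has dimension $D'$, so we may take the first $D'$ of the $u_i$
in it. The matrix $(u_i(\kappa_j))$ is unitriangular, and therefore
$$
\Delta=\det\bigl(f_i(\kappa_j)\bigr)\det\bigl(u_i(\gamma_j)\bigr).
$$
Lemma \ref{norms} gives $|u_i(\gamma_j)|\le\exp(CMm\chi_v+MLe_v)$ for all $i$.
If $i\le D'$, then $u_i=fq$ with $\|q\|\le e^{9mM\chi_v}$, so the same bound
holds with an extra factor $\epsilon$. Since $\log D\le CMm$, we obtain
$$
\log|\Delta|_v\le D'\log\epsilon+DM(Cm\chi_v+Le_v),
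$$
and this also holds with the term $D'\log\epsilon$ omitted. Thus
$$
c_v=\bigl(DM(Cm\chi_v+Le_v)-\log|\Delta|_v\bigr)/D'
$$
is non-negative and $\epsilon\ge e^{-c_v}$. By the product formula, $c$ is
moderate.
\eop

\begin{lem}\label{trace}
There is a moderate $c$ such that
$\max_{\gamma\in S^{m^2}}|\tr(Z\gamma)|_v\ge e^{-c_v}\|Z\|$ for every place $v$
and every endomorphism $Z$ of $\fg$ over $\Omega_v$.
\end{lem}

\pf{Proof.}
Choose a basis of $\End(\fg)$ in $S^{m^2}$, and let $\Delta$ be its determinant
with respect to the matrix units. This does not depend on the basis of $\fg$.
Cramer's rule, in an orthonormal basis, gives the inequality with
$c_v=\chi_v\log\bigl(m\cdot(m^2)!\bigr)+m^4e_v-\log|\Delta|_v\ge0$.
\eop

The following proposition is a version, for Grassmannians and with polynomial
constants, of the uniform spectral gap of \cite{bb}.

\begin{prop}\label{expand}
Let $\nu$ be a finitely supported probability measure on the set of proper
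non-zero subspaces of $\fg$ over $\qb$. Then
$\eta=\max_{s\in S}\|s\nu-\nu\|_1$ is at least $(mA)^{-C}$.
\end{prop}

\pf{Proof.}
Take $F$ from Lemma \ref{remez} with $k=M=2$ and $L=m^4$, so that $|F|\le m^4$.
Let $c$ be the sum of the functions in Lemmas \ref{remez} and \ref{trace} and of
$m^4e+Cm\chi+\log^+(1/|2|)$, with $C$ large. Apply Lemma \ref{place} with
$Q=m+2$, and work at the resulting place. Then $e^{18m\chi}\le e^b$ and
$|2|\ge e^{-b}$. Also $\ell\le b$ on $S^{m^4}$ and at $\exp(\pm\ad X_\theta)$.

By Lemma \ref{trace}, some $g\in xS^{m^2}$ has $|\tr g|\ge e^{(m+1)b}$. So $g$
has an eigenvalue of modulus at least $e^{mb}$, while $\ell(g)\le2mb$. Since
$1$ is also an eigenvalue, there is $\tau\ge1$ such that every eigenvalue has
modulus at most $\tau$ or at least $e^b\tau$, and both cases occur. Let $P$ be
the spectral projection onto the larger eigenvalues. Lemma \ref{calc}, with
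$\delta=x=1$, gives
\begin{equation}\label{Pnorm}
\|P\|,\ \|1-P\|\le e^{10m^3b}.
\end{equation}
For $u\ne0$ put $\omega(u)=\|Pu\|/\|(1-P)u\|\in[0,\infty]$. Let
$\epsilon=e^{-(10m^3+22)b}$. We take all vectors and subspaces over one local
field in $\Omega_v$, over which $S$, $\beta_v$, $P$ and the support of $\nu$
are defined.

\pf{Claim 1:} Some power $z$ of $g$, of polynomial word length, satisfies
$\omega(zu)\ge\epsilon^{-2}\omega(u)$ for all $u\ne0$.

\smallskip
Let $y$ be an operator on a subspace of $\fg$ with $\|y\|\le te^a$, where
$a\ge0$, and with eigenvalues $\lambda_0,\lambda_1,\ldots$ of modulus at most
$t$. Newton's interpolation formula gives
$$
y^n=\sum_jh_{n-j}(\lambda_0,\ldots,\lambda_j)\prod_{i<j}(y-\lambda_i),
$$
where $j$ is less than the dimension and the complete symmetric polynomial
$h_{n-j}$ has $\binom nj$ terms. Hence $\|y^n\|\le(2n)^{m\chi}e^{ma}t^n$. Apply
this to $g$ on $\ker P$, with $t=\tau$ and $a=2mb$, and to $g^{-1}$ on the
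image of $P$, with $t=(e^b\tau)^{-1}$ and $a=4mb$. We get
$$
\omega(g^nu)\ge(2n)^{-2m\chi}e^{(n-6m^2)b}\omega(u).
$$
As $b\ge\chi$, a polynomial $n$ suffices.

\pf{Claim 2:} For every proper non-zero subspace $W$ there are $\gamma\in F$
and a non-zero $u'\in\gamma W$ with
${\rm dist}(Pu',\gamma W)\ge e^{-20b}\|u'\|$.

\smallskip
The semisimple part of $g$ is conjugate into $T^+$. So $P$ is conjugate under
$G(\Omega_v)$ to the coordinate projection $P_0$ onto a sum of positive root
spaces which includes that of $\theta$. Let $\xi$ be the coordinate of
$X_{-\theta}$, and put $Y=\ad X_\theta$. The operator $[Y,[Y,P_0]]$ has weight
$2\theta$ and sends $X_{-\theta}$ to $-2X_\theta$. It therefore equals
$-2X_\theta\otimes\xi$, and further brackets with $Y$ vanish. Thus
\begin{equation}\label{rankone}
e^YP_0e^{-Y}+e^{-Y}P_0e^Y-2P_0=-2X_\theta\otimes\xi .
\end{equation}
The group $U^+$ commutes with $Y$ and with $X_\theta\otimes\xi$, and $T$
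commutes with $P_0$. Since $G(\Omega_v)=KU^+T$, equation (\ref{rankone}) holds
with $\kappa^{-1}P\kappa$ in place of $P_0$, for some $\kappa\in K$.

Choose a unit vector $u\in W$ and a unit functional $\phi$ vanishing on $W$.
Define $f\in R_2$ by $f(h)=\phi(h^{-1}Phu)$. With
$h_\pm=\kappa e^{\pm Y}\kappa^{-1}$ we obtain
$$
f(h_+h)+f(h_-h)-2f(h)=-2\,\phi(h^{-1}\kappa X_\theta)\,\xi(\kappa^{-1}hu).
$$
The two factors on the right have the form $\tr(Zh^{-1})$ and $\tr(Z'h)$, with
$\|Z\|\,\|Z'\|=1$. By Lemmas \ref{trace} and \ref{norms}, their norms as
functions of $h$ are at least $e^{-3b}\|Z\|$ and $e^{-3b}\|Z'\|$. By Lemma
\ref{norms} again, the right hand side has norm at least $e^{-8b}$, and the
left hand side has norm at most $e^{5b}\|f\|$. So $\|f\|\ge e^{-13b}$, and
Lemma \ref{remez} gives $\gamma\in F$ with $|f(\gamma)|\ge e^{-14b}$. The
functional $\phi\circ\gamma^{-1}$ vanishes on $\gamma W$, and
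$\ell(\gamma)\le b$. Hence $u'=\gamma u$ is as required.

\medskip
For $t>0$, let $\Phi_t(W)$ be the largest dimension of a subspace of $W$ on
whose non-zero vectors $\omega>t$. Let $\mathcal Y$ be the set of $W$ with
$\Phi_\epsilon(W)>\Phi_{1/\epsilon}(W)$.

\pf{Claim 3:} If $W\notin\mathcal Y$, then
${\rm dist}(Pu,W)\le e^{-21b}\|u\|$ for all $u\in W$.

\smallskip
The space $W$ has a basis $(u_i)$ which is orthogonal for both of the seminorms
$p(u)=\|Pu\|$ and $q(u)=\|(1-P)u\|$. This is clear if $p=0$ on $W$. Otherwise,
let $u_1$ maximise $\omega$ on $W$, and choose a functional $\psi$ with
$\psi(u_1)=1$ and $|\psi(u)|p(u_1)\le p(u)$. By maximality we also have
$|\psi(u)|q(u_1)\le q(u)$. So $\ker\psi$ is orthogonal to $u_1$ for both
seminorms, and we continue by induction.

It follows that $\Phi_t(W)$ is the number of $i$ with $\omega(u_i)>t$. If
$W\notin\mathcal Y$, then each $\omega(u_i)$ is greater than $1/\epsilon$ or at
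most $\epsilon$. Write $u=u^++u^-$ accordingly. Then
$Pu-u^+=Pu^--(1-P)u^+$, and these two terms have norms at most $\epsilon q(u)$
and $\epsilon p(u)$. Claim 3 now follows from (\ref{Pnorm}).

\medskip
By Claims 2 and 3, every $W$ is moved into $\mathcal Y$ by some element of $F$.
Since $\|\gamma\nu-\nu\|_1\le j\eta$ for $\gamma\in S^j$, this gives
$$
1\le\sum_{\gamma\in F}(\gamma\nu)(\mathcal Y)
\le m^4\bigl(\nu(\mathcal Y)+m^4\eta\bigr).
$$
By Claim 1, $\Phi_{1/\epsilon}(zW)\ge\Phi_\epsilon(W)$. So $z$ never decreases
$\Phi_{1/\epsilon}$, and increases it on $\mathcal Y$. As this function takes
integer values between $0$ and $m$, we have
$\nu(\mathcal Y)\le m\|z\nu-\nu\|_1$, which is at most a polynomial multiple of
$\eta$. The proposition follows.
\eop

\begin{prop}\label{esc}
For each $k\ge1$ there is $L\le(mA)^C\log(k+1)$ such that no non-zero element
of $R_k$ vanishes on $S^L$.
\end{prop}

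\pf{Proof.}
We may work over $\qb$. Let $\eta_0=(mA)^{-C}$ be the bound in Proposition
\ref{expand}. Let $\mathbf H$ be a proper algebraic subgroup of $G$, and let
$\mathcal B$ be a non-empty finite subset of $\Gamma/(\Gamma\cap\mathbf H)$.
Then
\begin{equation}\label{grow}
|S\mathcal B|\ge(1+\eta_0/2)|\mathcal B|.
\end{equation}
Indeed, if $\dim\mathbf H>0$, apply Proposition \ref{expand} to the image of
the uniform measure on $\mathcal B$ under
$\gamma\mapsto\gamma\,{\rm Lie}(\mathbf H)$. If $\mathbf H$ is finite, replace
$\mathcal B$ by its preimage in $\Gamma$ and use $\gamma\mapsto\gamma W$ for
any line $W$.

Suppose that $0\ne f\in R_k$ vanishes on $S^{mn}$. For $0\le j\le m$ put
$$
Z_j=\{x\in G:\ f(\gamma x)=0\hbox{ for all }\gamma\in S^{jn}\}.
$$
These varieties decrease, contain $1$, and have dimension less than $m$. So
$\dim Z_j=\dim Z_{j+1}$ for some $j$. Let $Y$ be an irreducible component of
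$Z_{j+1}$ of this dimension. For $\gamma\in S^n$, the translate $\gamma Y$ is
an irreducible component of $Z_j$. The stabiliser of $Y$ is a proper algebraic
subgroup, so by (\ref{grow}) there are at least $(1+\eta_0/2)^n$ such
translates.

Now $G$ is a connected component of the variety of Lie algebra endomorphisms of
$\fg$, which is defined by quadrics in $m^2$ variables. By B\'ezout's
inequality \cite{hei}, a variety defined by equations of degree at most $k+1$
in $m^2$ variables has at most $(k+1)^{m^2}$ irreducible components. Therefore
$n\le Cm^2\eta_0^{-1}\log(k+1)$.
\eop

\section{The proof of the strong Tits alternative}

We now play ping-pong with contracting elements and a separating set, in the
manner of Breuillard and Gelander \cite{bg1}. The separation comes from Lemma
\ref{remez}.

\begin{prop}\label{pingpong}
If $E^*\ge1/A$ with $A\ge1$, then $\Gamma$ contains a free pair of word length
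at most $(mA)^C$.
\end{prop}

\pf{Proof.}
Put $k=8m$. Since $\dim R_{jk}\le(jk+1)^{m^2}$, there is a polynomial $M$ with
$\dim R_M\le2\dim R_{M-k}$. By Proposition \ref{esc}, Lemma \ref{remez} applies
with a polynomial $L$. Let $F$ and $c$ be given by that lemma. Apply Lemma
\ref{place} to the moderate function $c+8mLe+Cm^2\chi$, with $C$ large and
$Q=20m$. We work over $\Omega_v$ at the resulting place, and put $B=e^b$. Then
$B>1$, and $B\ge2$ if $\chi=1$.

Write $x=\kappa a\kappa'$ with $a\in T^+$. As $\theta$ is a sum of at most $m$
simple roots, some simple root $\alpha$ has $|\alpha(a)|\ge B^{20}$. Let $w$ be
the exterior product of the root vectors of all positive roots involving
$\alpha$, scaled to have norm $1$. It is a highest weight vector, and its
weight $\lambda$ is a positive multiple of the fundamental weight of $\alpha$.
Let $V$ be the irreducible module which it generates in the exterior algebra of
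$\fg$, and let $w^*$ be the coordinate of $w$. In the rest of this proof,
operators act on $V$. We have $\|\gamma^{\pm1}\|\le e^{mLe_v}\le B$ for
$\gamma\in F$.

Call non-zero multiples of the vectors $gw$, and of the functionals
$w^*\circ g$, {\sl special}. By the Iwasawa decompositions we may take
$g\in K$ here.

\pf{Claim 1:} Given at most eight triples $(\phi_i,u_i,n_i)$, where $\phi_i$
and $u_i$ are special of norm $1$ and $n_i=\pm1$, there is $\gamma\in F$ with
$|\phi_i(\gamma^{n_i}u_i)|\ge B^{-1}$ for all $i$.

\smallskip
Each function $h\mapsto\phi_i(h^{n_i}u_i)$ lies in $R_m$ and has norm $1$. By
Lemma \ref{norms}, their product has norm at least $e^{-Cm^2\chi}$. So at some
$\gamma\in F$ it has absolute value at least $e^{-c_v-Cm^2\chi}$. Each factor
is at most $e^{mLe_v}$ there, and the claim follows.

\medskip
Say that $g$ is {\sl $\epsilon$-contracting}, with data $(t,u,\phi)$, if
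$g=t(u\otimes\phi+Z)$, where $u$ and $\phi$ are special of norm $1$ and
$\|Z\|\le\epsilon$. Let $\sigma(g)$ be the distance from $g$ to the operators of
rank at most one. The weights of $V$ other than $\lambda$ are $\lambda-\alpha$
and weights below it. Hence, if $g\in Ka'K$ with $a'\in T^+$, then
$$
\|g\|=|\lambda(a')|,\qquad \sigma(g)=|\lambda(a')/\alpha(a')|,
$$
and $g$ is $(\sigma(g)/\|g\|)$-contracting with $|t|=\|g\|$. In particular
$\sigma(x)\le B^{-20}\|x\|$.

\pf{Claim 2:} There is $y\in xFx^{-1}$ such that $y$ and $y^{-1}$ are both
$B^{-18}$-contracting with $|t|\ge B^{19}$.

\smallskip
Write $x^{-1}=\kappa_1a_1\kappa_1'$ with $a_1\in T^+$. By Claim 1, there is
$\gamma_0\in F$ with $|w^*(\kappa'\gamma_0^{\pm1}\kappa_1w)|\ge B^{-1}$. Put
$y=x\gamma_0x^{-1}$. Since $w^*(aha_1w)=\lambda(a)\lambda(a_1)w^*(hw)$, we have
$$
\|y^{\pm1}\|\ge B^{-1}\|x\|\,\|x^{-1}\|.
$$
Also $\sigma(y^{\pm1})\le B\sigma(x)\|x^{-1}\|$ and
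$\|x^{-1}\|\ge1/\sigma(x)$. This gives the claim.

\medskip
Let $(t_\pm,u_\pm,\phi_\pm)$ be the data of $y^{\pm1}$. Multiplying a
contracting element on one side by an element of $F^{\pm1}$ moves $u$ or $\phi$
by that element. After rescaling, $\epsilon$ grows by a factor at most $B^2$
and $|t|$ falls by a factor at most $B$. We denote the data obtained in this
way for an element $h$ by $(t_h,u_h,\phi_h)$.

Choose $\gamma_1\in F$ with $|\phi_\pm(\gamma_1^{\pm1}u_\pm)|\ge B^{-1}$, the
signs being equal, and put $g_1=\gamma_1y$. Then choose $\gamma_2\in F$ with
$|\phi_h(\gamma_2^{\pm1}u_{h'})|\ge B^{-1}$ for all
$h,h'\in\{g_1,g_1^{-1}\}$. These are eight conditions. Put
$g_2=\gamma_2g_1\gamma_2^{-1}$. Each of the four letters
$h=g_1^{\pm1},g_2^{\pm1}$ is $B^{-12}$-contracting with $|t_h|\ge B^{16}$, and
$$
|\phi_h(u_{h'})|\ge B^{-4}\quad\hbox{unless $h'$ is the letter inverse to $h$.}
$$
For such $h$ and $h'$, let $\|u-u_{h'}\|\le B^{-5}$. Then
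$B^{-1}\le\|u\|\le B$ and $|\phi_h(u)|\ge B^{-5}$. It follows that
$$
hu=t_h\phi_h(u)\,u',\qquad\|u'-u_h\|\le B^{-6},\qquad|t_h\phi_h(u)|\ge B^{11}.
$$
By induction, a reduced word $h_j\cdots h_1$ with $j\ge1$ sends the unit vector
$u_{h_1}$ to a vector of norm at least $B^{11j-1}>1$. So $g_1,g_2$ is a free
pair, and it has polynomial word length.
\eop

\pf{Proof of Theorem \ref{main}.}
Since $\Gamma$ is not virtually solvable, $\fs(\Gamma)\ne0$. It is a sum of at
most $d^2/3$ simple ideals, which $\Gamma$ permutes. Let $\fg$ be one of them,
of dimension $m\le d^2$. In case (i), choose it so that a power of the given
element preserves it and has an eigenvalue on it which is not a root of unity.

The elements of $\Gamma$ which preserve $\fg$ and act on it by inner
automorphisms form a subgroup of index at most $2d^2$. By Schreier's lemma,
this subgroup is generated by its intersection with $S^{4d^2}$. Its image
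$\Gamma_1$ in the adjoint group $G$ of $\fg$ is Zariski dense. Let $S_1$ be the
resulting generating set of $\Gamma_1$. It contains the image of a positive
power of each element of $S$. So hypothesis (i) passes to $S_1$. Hypothesis
(ii) passes to $\Gamma_1$, because algebraic representations preserve
diagonalisability.

Next we specialise to $\qb$. Choose a basis $(\gamma_i)$ of $\End(\fg)$ in
$S_1^{m^2}$. Let $\mathcal A\subset\bc$ be the $\qb$-algebra generated by the
entries of $S_1$ and the inverse of $\det(\tr\gamma_i\gamma_j)$. For any
$\qb$-homomorphism $\pi:\mathcal A\to\qb$, the group $\pi(\Gamma_1)<G(\qb)$
spans $\End(\fg)$. If it is infinite then it is Zariski dense, since the Lie
algebra of its closure is a non-zero invariant subspace of $\fg$.

Suppose first that all elements of $S_1^{2m^2+1}$ have algebraic trace. Then
the $\qb$-span of the $\gamma_i$ contains $1$ and is stable under $S_1$, so all
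traces in $\Gamma_1$ are algebraic. Any $\pi$ preserves these traces. Hence
$\pi$ acts on $\Gamma_1$ as conjugation by an element of ${\rm GL}(\fg)$, and it
preserves our hypotheses.

Suppose instead that some $\gamma\in S_1^{2m^2+1}$ has transcendental trace. By
Chevalley's theorem on constructible sets, $\pi(\tr\gamma)$ takes all but
finitely many values in $\qb$. Choose $\pi$ so that it is not an algebraic
integer. Then $\pi(\Gamma_1)$ is infinite, and its generating set
$\pi(S_1)^{2m^2+1}$ satisfies hypothesis (i) of Proposition \ref{height}.

In both cases Propositions \ref{height} and \ref{pingpong} give a free pair of
the required length in $\pi(\Gamma_1)$. The same words give a free pair in
$\Gamma$.
\eop

\pf{Proof of Theorem \ref{escape}.}
Specialise as above, and apply Propositions \ref{height} and \ref{esc}. For the
resulting $L$, the matrix of values of a rational basis of $R_k$ on $\pi(S)^L$
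has rank $\dim R_k$. Specialisation cannot increase rank, so the same is true
on $S^L$.
\eop

\begin{example}\label{ex}\rm
Let $a,b$ be a free pair in ${\rm SU}(2)$, and let $d=4k$. In
${\rm SU}(2)^{2k}\rtimes\bz/2k<{\rm U}(d)$, take as generators the cyclic
shift, $a$ in coordinate $0$, and $b$ in coordinate $k$. Both (i) and (ii) of
Theorem \ref{main} apply. In a word of length less than $k$, no coordinate
receives both $a^{\pm1}$ and $b^{\pm1}$. So such a word is trivial whenever it
is trivial in the metabelian group $(\bz^2)^{2k}\rtimes\bz/2k$. Therefore
$[[x,y],[x^{-1},y]]=1$ for all words $x,y$ of length less than $k/16$, and
$N\ge d/64$.
\end{example}

\section{J{\o}rgensen's inequality, collars and volumes}

The adjoint representation embeds the isometry group of $X$ in
${\rm GL}(d,\bc)$ with $d\le n^2$, and it sends semisimple isometries to
diagonalisable matrices. The link with Theorem \ref{main} is the usual
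comparison between word growth and volume growth.

\begin{lem}\label{entropy}
Let $S$ be a generating set of a discrete group of isometries of $X$, with
$\rho(x,sx)\le\epsilon$ for all $s\in S$. If $S^N$ contains a free pair, then
$\epsilon\ge(\log3)/((n-1)N)$.
\end{lem}

\pf{Proof.}
At least $3^j$ elements move $x$ by at most $jN\epsilon$. By discreteness and
volume comparison, the number of such elements is $O(e^{(n-1)jN\epsilon})$ as
$j\to\infty$.
\eop

\pf{Proof of Theorem \ref{jorg}.}
Suppose that $\Gamma=\langle g_1,\ldots,g_r\rangle$ is discrete and
non-elementary. Then $g_1$ has a conjugate in $\Gamma$ with which it shares no
fixed point, and all high powers of these two elements form free pairs. So
$\Gamma$ is not virtually solvable, and no positive power of $g_1$ lies in the
solvable radical of its Zariski closure. Hence $g_1$ acts on $\fs(\Gamma)$ with
infinite order. This action is diagonalisable, so it has an eigenvalue which is
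not a root of unity. Now apply Theorem \ref{main}(i) and Lemma \ref{entropy}.
\eop

\pf{Proof of Theorem \ref{marg}.}
By Theorem \ref{main}(ii) and Lemma \ref{entropy}, the group in question is
virtually solvable. By the Lie--Kolchin theorem it has a triangularisable
subgroup of finite index. Commutators in that subgroup are both unipotent and
diagonalisable, so they are trivial. Finally, in a cocompact discrete group
every element attains its minimal displacement, and so is semisimple.
\eop

\pf{Proof of Corollary \ref{geom}.}
(i) Take $C$ as in Theorem \ref{jorg}. The element $g$ moves each point of its
tube by less than $n^{-C}$. If the tubes of $g$ and $g'$ meet, then the discrete
group $\langle g,g'\rangle$ is elementary, so $g$ and $g'$ have the same axis.
Taking $g'$ conjugate to $g$ gives precise invariance.

(ii) Let $\epsilon$ be the constant of Theorem \ref{marg}. The function
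$\delta(x)=\min_{\gamma\ne1}\rho(x,\gamma x)$ attains a positive maximum at
some point $x$. Suppose that $\delta(x)<\epsilon$. The elements which move $x$
by at most $\epsilon$ generate a virtually abelian group $\Gamma_0$ with no
parabolic elements. So $\Gamma_0$ preserves a point or a geodesic, which we
call $Y$.

Move $x$ a short distance directly away from $Y$, to a point $x'$. The nearest
point projection onto the closed $\rho(x,Y)$-neighbourhood of $Y$ commutes with
$\Gamma_0$ and sends $x'$ to $x$. As the curvature is negative, it follows that
$\rho(x',\gamma x')>\rho(x,\gamma x)$ for $1\ne\gamma\in\Gamma_0$. The elements
outside $\Gamma_0$ still move $x'$ by more than $\delta(x)$. Thus
$\delta(x')>\delta(x)$, a contradiction.

Hence the ball of radius $\epsilon/2$ about $x$ embeds in $X/\Gamma$. Its
volume is at least that of the Euclidean ball of the same radius, and so at
least $(\epsilon/\sqrt n)^n$.
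\eop

\end{document}
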